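\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem*{mainapp*}{Main Application}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\nn}{\mathfrak n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}

\title[Pointwise positivity of almost all Schur forms]{Pointwise positivity of almost all Schur forms and the optimal twist in Griffiths' conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

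\begin{abstract}
Let $(E,h)$ be a Griffiths positive vector bundle of rank $r$ over a complex manifold. Griffiths conjectured that all its Schur forms are weakly positive, and Du has recently shown that this fails for $r\ge 9$. We prove that the conjecture is nevertheless true for almost all Schur forms, in every rank. It holds for every partition whose consecutive nonzero parts differ by at least a constant depending only on the number of parts. In fixed rank, this covers a proportion $1-O(1/k)$ of the Schur polynomials of degree $k$.

As an application of the method, we show that \emph{all} the Schur forms of degree $k$ of $E\otimes(\det E)^{\varepsilon}$ are weakly positive as soon as $\varepsilon\ge C(r)/\sqrt k$. The order $1/\sqrt k$ is optimal for every $r\ge10$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(E,h)\to X$ be a holomorphic Hermitian vector bundle of rank $r$, and let $\theta=\frac{i}{2\pi}\Theta(E,h)$ be its normalized Chern curvature. The bundle is \emph{Griffiths positive} (resp. \emph{semipositive}) if the $(1,1)$-form $\langle\theta v,v\rangle_h$ is positive definite (resp. semidefinite) for every nonzero $v\in E$. A partition
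\[
\mu=(\mu_1\ge\dots\ge\mu_d>0),\qquad |\mu|=k,\qquad d\le r,
\]
determines a Schur polynomial $s_\mu$ in the Chern roots. Evaluating it on $\theta$ gives the \emph{Schur form} $s_\mu(E,h)$, a closed real $(k,k)$-form on $X$. With this indexing, $s_{(1^k)}(E,h)$ is the $k$-th Chern form and $s_{(k)}(E,h)$ is the $k$-th signed Segre form. Thus $s_\mu$ is the polynomial denoted by $S_\sigma$ in \cite{DF22}, with $\sigma$ conjugate to $\mu$.

A real $(k,k)$-form is \emph{weakly positive} (resp. \emph{weakly semipositive}) if it restricts to a positive (resp. non negative) volume form on every complex $k$-plane tangent to $X$. In its weakest formulation, Griffiths' conjecture \cite{Gri69} predicts that the Schur forms of a Griffiths positive bundle are weakly positive. Its numerical counterpart for ample bundles is the theorem of Fulton and Lazarsfeld \cite{FL83}.

The prediction has been confirmed for $c_2$ \cite{Gri69,Fag22a}, for the signed Segre forms \cite{Gul12}, for $c_1c_2-c_3$ in rank three \cite{Fag22a}, and for $c_3$ \cite{Wan26}. Diverio and Fagioli \cite{DF22} proved it for a cone of positive combinations of Schur forms by integrating along flag bundles; see also \cite{Fag22b}. To the best of our knowledge, it had not been proved for any Schur form with $d\ge4$. On the other hand, Du \cite{Du26} has constructed Griffiths positive bundles of every rank $r\ge9$ whose top Chern form is negative somewhere. The problem is therefore to understand how much of the conjecture is true.

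Our main result (see Theorem \ref{thm:main}) says that almost all of it is.

\begin{mainthm*}
For every $d\ge1$ there is a constant $N(d)$ with the following property. Let $\mu$ be a partition with $d$ nonzero parts such that
\[
\mu_j-\mu_{j+1}\ge N(d),\qquad j=1,\dots,d-1.
\]
Then $s_\mu(E,h)$ is weakly (semi)positive for every Griffiths (semi)positive vector bundle $(E,h)$ of rank $r\ge d$ over any complex manifold.
\end{mainthm*}

The constant depends neither on the metric, nor on the rank, nor on the dimension. For fixed $r\ge2$, the number of partitions of $k$ with at most $r$ parts has order $k^{r-1}$, and only $O(k^{r-2})$ of them violate the hypothesis. Hence, \emph{in every rank, Griffiths' conjecture holds for a proportion $1-O(1/k)$ of the Schur polynomials of degree $k$}. All the exceptions lie within a bounded distance of the walls of the Weyl chamber. For $r\ge 9$, infinitely many exceptions do lie on the walls (Example \ref{ex:walls}).

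\medskip

In the last section we measure how far the remaining Schur forms can be from positive. For $\varepsilon\ge0$, let $E\otimes(\det E)^\varepsilon$ be the formal twist with curvature $\theta+\varepsilon\,c_1(E,h)\Id_E$. Locally, this is the curvature of the metric $h\cdot(\det h)^\varepsilon$. Griffiths' conjecture concerns $\varepsilon=0$, while for $\varepsilon\ge1$ positivity follows from theorems of Demailly--Skoda \cite{DS80} and Finski \cite{Fin22}. We determine the order of magnitude of the twist which is actually needed (see Corollary \ref{cor:twist} and Example \ref{ex:sharp}).

\begin{mainapp*}
For every $r$ there is a constant $C(r)$ such that, if $(E,h)$ is Griffiths (semi)positive of rank $r$, then all the Schur forms of degree $k$ of $E\otimes(\det E)^\varepsilon$ are weakly (semi)positive for
\[
\varepsilon\ge C(r)/\sqrt k.
\]
If $r\ge10$, there is $c(r)>0$ such that this conclusion fails for all large $k$ and all $0\le\varepsilon\le c(r)/\sqrt k$.
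\end{mainapp*}

Both results come from one estimate. We write a Schur form as an average over flags of oscillatory integrals on the unitary group $U(d)$. The integrands are determinants of matrices of unbounded size. Proposition \ref{prop:loc} localizes such an integral on a subgroup, with a relative error which is uniform in the size and in the curvature tensor. For the Main Theorem the subgroup is a torus, and the localized integral is a coefficient of a real stable polynomial. The constants could be computed from the proofs, but they are very large and we make no attempt to optimize them.

\begin{rem}
Several ingredients are borrowed. The translation of Griffiths' problem into the language of positive linear maps is due to Finski \cite{Fin22}, and the apolar formula in the proof of Lemma \ref{lem:apolar} is used for the top Chern form in \cite{Du26}. Gurvits' operator scaling \cite{Gur04} was applied to Chern forms by Wan \cite{Wan26}. The triangular version in Lemma \ref{lem:scaling}, and the idea of reducing it to the doubly stochastic case, come from Franks \cite{Fra18}. The rules (ii) and (iii) of Lemma \ref{lem:calculus} are familiar for noncommutative Dirichlet forms \cite{AH77,DL92}. Finally, we use a coefficient bound of Gurvits, Klein and Leake \cite{GKL24}.
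\end{rem}

\section{Schur forms, flags and positive maps}

We write $M_d$ for the algebra of complex $d\times d$ matrices and $1$ for any identity matrix. The operator norm is $|Z|$, the trace norm is $\|Z\|_1$, and $Y\circ Z=\frac12(YZ+ZY)$. Projections are orthogonal, and Haar measures have mass one. A linear map between matrix algebras is \emph{positive} if it preserves positive semidefiniteness. It is \emph{strictly positive} if it sends every nonzero $Z\ge0$ to a positive definite matrix.

Unless otherwise stated, \emph{the constants $C,c>0$, and those implicit in $O(\cdot)$, $\lesssim$ and $\gtrsim$, depend only on $d$}.

Fix a partition $\mu$ of $k$ with $d$ nonzero parts, and set $\mu_{d+1}=0$. For a square matrix $Z$ of size at least $d$, let $Z_{\le j}$ be its upper left $j\times j$ block, and put
\[
\Delta_\mu(Z)=\prod_{j=1}^d(\det Z_{\le j})^{\mu_j-\mu_{j+1}}.
\]
This is the diagonal matrix coefficient of a unit highest weight vector in the irreducible representation $V_\mu$ of $GL_r$, whose character is $s_\mu$. By Schur's lemma,
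\begin{equation}\label{eq:flag}
s_\mu(Z)=\dim V_\mu\int_{U(r)}\Delta_\mu(u^*Zu)\,du,\qquad Z\in M_r.
\end{equation}
The integrand depends only on the flag defined by $u$. Being a polynomial identity, \eqref{eq:flag} applies to the matrix $(\theta_{ab})$ of $\theta$ in a unitary basis of a fiber $E_x$. So it is enough to study the sign of $\Delta_\mu(\theta)$ in an arbitrary unitary basis.

Fix such a basis and a complex $k$-plane $T\subset T_{X,x}$ with linear coordinates $z_1,\dots,z_k$. Define $\Phi\colon M_d\to M_k$ by
\begin{equation}\label{eq:Phi}
\sum_{a,b=1}^dZ_{ab}\,\theta_{ab}|_T=i\sum_{p,q=1}^k\Phi(Z)_{pq}\,dz_p\wedge d\bar z_q .
\end{equation}
For $Z_{ab}=\bar v_av_b$ the left hand side is $\langle\theta v,v\rangle_h|_T$. Hence $\Phi$ is positive if $(E,h)$ is Griffiths semipositive, and strictly positive if $(E,h)$ is Griffiths positive. Set
\[
J_\mu(\Phi)=\int_{U(d)}\det\Phi(U)\,\overline{\Delta_\mu(U)}\,dU .
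\]
The substitution $U\mapsto U^*$ shows that this number is real.

\begin{lem}\label{lem:apolar}
There is $\gamma_\mu>0$ such that every homogeneous polynomial $p$ of degree $k$ on $M_d$ satisfies
\begin{equation}\label{eq:fischer}
\Delta_\mu(\partial)\,p=\gamma_\mu\int_{U(d)}p(U)\,\overline{\Delta_\mu(U)}\,dU,\qquad \partial=(\partial/\partial Z_{ab}).
\end{equation}
Moreover, $\Delta_\mu(\theta)|_T=\gamma_\mu\,J_\mu(\Phi)\,dV$, where $dV=\bigwedge_p i\,dz_p\wedge d\bar z_p$.
\end{lem}

\begin{proof}
The Fischer product $(p,q)\mapsto\bar q(\partial)p$ and the product of $L^2(U(d))$ are both $U(d)\times U(d)$-invariant inner products on homogeneous polynomials of degree $k$. By the Cauchy decomposition, this space is a sum of pairwise non isomorphic irreducible representations, and $\Delta_\mu$ lies in one of them. The summands are orthogonal for both products, which are proportional on each summand. This gives \eqref{eq:fischer}.

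Now take the $k$-th power of \eqref{eq:Phi} and apply $\Delta_\mu(\partial)$. The left hand side gives $k!\,\Delta_\mu(\theta)|_T$, and the right hand side gives $k!\,\bigl(\Delta_\mu(\partial)\det\Phi\bigr)\,dV$.
\end{proof}

Let $D=\operatorname{diag}(\mu_1,\dots,\mu_d)$. We call $\Phi$ \emph{normalized} if $\Phi(1)=1$ and $\tr\Phi(Z)=\tr DZ$ for all $Z$.

\begin{lem}\label{lem:scaling}
If $\Phi$ is strictly positive, there are invertible matrices $a,b$ such that $\Phi'(Z)=a\,\Phi(bZb^*)\,a^*$ is normalized and $J_\mu(\Phi')$ is a positive multiple of $J_\mu(\Phi)$.
\end{lem}

\begin{proof}
On the group of upper triangular matrices $b$ with positive diagonal, consider
\[
\log\det\Phi(bb^*)-2\sum_j\mu_j\log b_{jj}.
\]
This function is invariant under positive scalars, since $|\mu|=k$. On the set $\tr bb^*=1$ the first term is bounded, by strict positivity, and the second tends to $+\infty$ when some $b_{jj}$ tends to $0$. So the minimum is attained at some $b$.

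Take $a=\Phi(bb^*)^{-1/2}$. Then $\Phi'(1)=1$, and the function associated with $\Phi'$ is minimal at the identity. Differentiating there gives $\tr\Phi'(y+y^*)=\tr D(y+y^*)$ for all upper triangular $y$ with real diagonal. Hence $\Phi'$ is normalized. Finally, the substitution $Z\mapsto bZb^*$ changes $\partial$ into $b^{\mathsf T}\partial\,\bar b$, and $\Delta_\mu(b^{\mathsf T}\partial\,\bar b)=\prod_jb_{jj}^{2\mu_j}\,\Delta_\mu(\partial)$. The last assertion follows from \eqref{eq:fischer}.
\end{proof}

\subsection{Balanced maps and their energy}

We call a positive map $\Psi\colon M_d\to M_{md}$ \emph{balanced} if $\Psi(1)=1$ and $\tr\Psi(Z)=m\tr Z$. To such a map we attach
\begin{gather*}
f(U)=\frac{\det\Psi(U)}{(\det U)^m},\qquad
\Gamma(Y,Z)=\Psi(Y\circ Z)-\Psi(Y)\circ\Psi(Z),\\
\EE(Y,Z)=\tr\Gamma(Y,Z)=m\tr YZ-\tr\Psi(Y)\Psi(Z).
\end{gather*}
Since $\Psi$ is positive and unital, we have $|\Psi(Z)|\le|Z|$ by the Russo--Dye theorem, and $\Gamma(H,H)\ge0$ for Hermitian $H$ by Kadison's inequality \cite[\S2.3]{Bha07}. We call $\EE(H)=\EE(H,H)\ge0$ the \emph{energy} of $H$. For $Z=H_1+iH_2$ with $H_1,H_2$ Hermitian, put
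\[
[Z]^2=\EE(Z,Z^*)=\EE(H_1)+\EE(H_2).
\]
Then $[\,\cdot\,]$ is a seminorm on $M_d$, and $[Z^*]=[Z]$. Note also that $\Gamma(1,\cdot)=0$.

A normalized map $\Phi$ gives a balanced map with $m=\mu_1$, namely
\begin{equation}\label{eq:Psi}
\Psi(Z)=\Phi(Z)\oplus\bigoplus_{j=1}^{d-1}(Z_{>j})^{\oplus(\mu_j-\mu_{j+1})},
\end{equation}
where $Z_{>j}$ is the lower right block of size $d-j$. For unitary $U$, Jacobi's identity on complementary minors reads $\overline{\det U_{\le j}}=\det U_{>j}/\det U$. Therefore, for the map \eqref{eq:Psi},
\begin{equation}\label{eq:Jf}
f(U)=\det\Phi(U)\,\overline{\Delta_\mu(U)},\qquad J_\mu(\Phi)=\int_{U(d)}f.
\end{equation}
Adding the contributions of the summands in \eqref{eq:Psi}, we also find
\begin{equation}\label{eq:energy}
\EE(Y,Z)=\tr\bigl(\Phi(Y\circ Z)-\Phi(Y)\Phi(Z)\bigr)+\frac12\sum_{a,b}|\mu_a-\mu_b|\,Y_{ab}Z_{ba}.
\end{equation}
Both terms are non negative when $Y=Z$ is Hermitian. The second is where the gaps of $\mu$ will be used.

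\begin{ex}[A model case]
Take $d=2$ and $\Psi(Z)=(Z_{11})^{\oplus m}\oplus(Z_{22})^{\oplus m}$. Then $f(U)=|U_{11}|^{2m}$ and $\EE(H)=2m|H_{12}|^2$. For large $m$, the function $f$ concentrates along the diagonal torus, with transverse profile $e^{-\EE/2}$. In general $f$ is complex valued, and the eigenvalues of $\EE$ may have unrelated orders of magnitude.
\end{ex}

\begin{lem}\label{lem:calculus}
Every balanced map has the following properties.
\begin{enumerate}
\item[(i)] $\|\Gamma(Y,Z)\|_1\le2[Y][Z]$.
\item[(ii)] If $Z$ is normal and $\varphi$ is $L$-Lipschitz on its spectrum, then $[\varphi(Z)]\le L[Z]$.
\item[(iii)] $[Y\circ Z]\lesssim|Y|[Z]+[Y]|Z|$. If $|Y|\le1$, then $[YZY]\lesssim[Z]+[Y]|Z|$.
\item[(iv)] $|f(U)|\le e^{-[U]^2/2}$ for all $U\in U(d)$.
\item[(v)] If $Y$ is Hermitian and $|Y|\le\frac12$, then $f(e^{iY})=\exp\bigl(-\frac12\EE(Y)+O(|Y|\,\EE(Y))\bigr)$.
\end{enumerate}
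\end{lem}

\begin{proof}
(i) For Hermitian $Y,Z$ and $s>0$, Kadison's inequality gives
\[
\pm2\Gamma(Y,Z)\le s\,\Gamma(Y,Y)+s^{-1}\Gamma(Z,Z).
\]
Since $-B\le A\le B$ implies $\|A\|_1\le\tr B$, optimizing in $s$ yields $\|\Gamma(Y,Z)\|_1\le[Y][Z]$. In general, split $Y$ and $Z$ into real and imaginary parts.

(ii) Let $Z=\sum z_aP_a$ be the spectral decomposition. For $a\ne b$ we have $\EE(P_a,P_b)=-\tr\Psi(P_a)\Psi(P_b)\le0$. As $\EE(1,\cdot)=0$, we obtain
\[
[Z]^2=\sum_{a<b}|z_a-z_b|^2\,\tr\Psi(P_a)\Psi(P_b),
\]
and likewise for $\varphi(Z)$.

(iii) For the first estimate we may assume that $Y,Z$ are Hermitian of norm one. Then $4\,Y\circ Z=(Y+Z)^2-(Y-Z)^2$, and (ii) applies. The second estimate follows from the first and the identity
\begin{equation}\label{eq:triple}
YZY=2\,Y\circ(Y\circ Z)-Y^2\circ Z.
\end{equation}

(iv) If the $\sigma_l$ are the singular values of $\Psi(U)$, then
\begin{equation}\label{eq:sing}
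[U]^2=\sum_l(1-\sigma_l^2),\qquad 0\le\sigma_l\le1 .
\end{equation}
Now use $\sigma^2\le e^{\sigma^2-1}$.

(v) Let $W=e^{isY}$, with $0\le s\le1$. We have $|\Psi(W)-1|\le|Y|$ and $\Psi(YW)=\Psi(Y)\circ\Psi(W)+\Gamma(Y,W)$. By (i) and (ii),
\[
\frac{d}{ds}\log f(W)=i\tr\bigl(\Psi(W)^{-1}\Gamma(Y,W)\bigr)=i\,\EE(Y,W)+O(|Y|\,\EE(Y)).
\]
By (ii) again, $[W-isY]\le|Y|[Y]$. So the derivative equals $-s\,\EE(Y)+O(|Y|\,\EE(Y))$, and we integrate in $s$.
\end{proof}

\section{A uniform localization formula on the unitary group}

Fix a balanced map $\Psi$. Given a $*$-subalgebra $\A\subset M_d$ containing $1$, let $G$ be its unitary group. Let $\nn$ be the space of Hermitian matrices orthogonal to $\A$ for the trace form. We consider the conditions
\begin{align}
|\EE(A,Z)|&\le K\,|A|\,|Z| &&\text{for all } A\in\A,\ Z\in M_d,\tag{H1}\label{H1}\\
\EE(Y)&\ge\Lambda\,|Y|^2 &&\text{for all } Y\in\nn.\tag{H2}\label{H2}
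\end{align}
The technical core of the paper is the following form of Laplace's method. It assumes no upper bound on $m$, nor on the energy along $\nn$.

\begin{prop}\label{prop:loc}
There is $C_0=C_0(d)$ such that, if \eqref{H1} and \eqref{H2} hold with $K\ge1$ and $\Lambda\ge C_0K^4$, then
\[
\int_{U(d)}f=\kappa\left(\int_Gf+O(\Lambda^{-1/8})\right)
\]
for some real number $\kappa>0$.
\end{prop}

We need two lemmas. The first describes $f$ transversally to $G$, even at points where $f$ vanishes. Its proof uses two estimates valid for square matrices of any size:
\begin{align}
|\det(B+F)-\det B|&\le e^{\|F\|_1}-1&&\text{if }|B|\le1,\label{eq:det1}\\
\det(1+F)&=\exp\bigl(\tr F+O(|F|\,\|F\|_1)\bigr)&&\text{if }|F|\le\tfrac12.\label{eq:det2}
\end{align}
For \eqref{eq:det1}, multiply on the right by a unitary matrix so that the lengths of the columns of $F$ are its singular values. Then expand by multilinearity and use Hadamard's inequality. For \eqref{eq:det2}, expand the logarithm.

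\begin{lem}\label{lem:factor}
Let $\tau$ be unitary, $t=\tau^2$, $Y$ Hermitian, and $R\ge1$. Assume that $[\tau]\le R$, $[Y]\le R$, and $|\EE(t^*,Z)|\le R^2|Z|$ for all $Z$. If $\eta:=R^2|Y|\le\frac18$, then
\[
f(\tau e^{iY}\tau)=e^{-\EE(Y)/2}\bigl(f(t)+O(\eta)\bigr).
\]
\end{lem}

\begin{proof}
Put $Z=e^{iY}-1$, so that $|Z|\le|Y|$ and $[Z]\le R$. Put $a=\Psi(\tau)$, $b=\Psi(t)$ and $B=\Psi(Z)$. Let $u$ be a unitary factor in a polar decomposition of $a$. By \eqref{eq:sing}, and since $b=a^2+\Gamma(\tau,\tau)$, we have
\begin{equation}\label{eq:polar}
\|a-u\|_1\le R^2,\qquad\|b-u^2\|_1\le4R^2.
\end{equation}
Applying \eqref{eq:triple} to both $\tau Z\tau$ and $aBa$ gives
\[
\Psi(\tau Z\tau)-aBa=2\,a\circ\Gamma(\tau,Z)+2\,\Gamma(\tau,\tau\circ Z)-\Gamma(\tau,\tau)\circ B-\Gamma(t,Z).
\]
By Lemma \ref{lem:calculus}, the right hand side has trace norm $O(R^2)$. Hence $S=u^*\Psi(\tau Z\tau)u^*$ satisfies
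\[
|S|\le|Y|,\qquad|S-B|\le2|Y|,\qquad\|S-B\|_1\lesssim R^2.
\]
The trace of $S-B$ is much smaller. Indeed, by \eqref{eq:polar} and the hypothesis on $t^*$,
\begin{align*}
\tr S&=\tr\bigl(b^*\Psi(\tau Z\tau)\bigr)+O(\eta)\\
&=m\tr Z-\EE(t^*,\tau Z\tau)+O(\eta)=\tr B+O(\eta).
\end{align*}
Thus $F=(1+B)^{-1}(S-B)$ satisfies $|F|\le3|Y|$, $\|F\|_1\lesssim R^2$ and $\tr F=O(\eta)$. By \eqref{eq:det2},
\[
\det(1+S)=\det(1+B)\det(1+F)=e^{O(\eta)}\det\Psi(e^{iY}).
\]
On the other hand, with $S'=u^*Su$,
\[
\Psi(\tau e^{iY}\tau)=b+u^2S'=\bigl(b+(u^2-b)S'(1+S')^{-1}\bigr)(1+S').
\]
Using \eqref{eq:polar} and \eqref{eq:det1}, we get
\[
\det\Psi(\tau e^{iY}\tau)=\bigl(\det b+O(\eta)\bigr)\,e^{O(\eta)}\det\Psi(e^{iY}).
\]
Divide by $(\det t\,\det e^{iY})^m$, and apply Lemma \ref{lem:calculus} (iv) and (v).
\end{proof}

The main term in Proposition \ref{prop:loc} has a factor $\kappa$ which can be arbitrarily small in terms of $\Lambda$. A pointwise bound on $f$ away from $G$ is therefore not enough, and we also need to control volumes.

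\begin{lem}\label{lem:volume}
For $\rho\ge1$, the Haar measure of $\{U:[U]\le\rho\}$ is at most $C$ times the Lebesgue measure of $\{H=H^*:|H|\le1,\ [H]\le C\rho\}$.
\end{lem}

\begin{proof}
Cover $U(d)$ by $O(1)$ sets of diameter at most $\frac12$. Suppose that one of them contains a point $U_0$ with $[U_0]\le\rho$. The spectrum of $U_0$ misses an open arc of length $2\pi/d$, so some branch of the square root is $O(1)$-Lipschitz on it. By Lemma \ref{lem:calculus} (ii), we have $U_0=\tau^2$ with $\tau$ unitary and $[\tau]\lesssim\rho$.

Let $U$ be any point of the same set with $[U]\le\rho$. Then $W=\tau^*U\tau^*$ satisfies $|W-1|\le\frac12$, and $[W]\lesssim\rho$ by Lemma \ref{lem:calculus} (iii). Taking the logarithm, we get $U=\tau e^{iH}\tau$ with $|H|\le1$ and $[H]\lesssim\rho$. The map $H\mapsto\tau e^{iH}\tau$ has Jacobian $O(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
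We may assume $\nn\ne0$. Put
\[
R=\Lambda^{1/8},\qquad\mathcal B=\{Y\in\nn:[Y]\le R\},\qquad\gamma=\int_\nn e^{-\EE(Y)/2}\,dY.
\]
By taking $C_0$ large, we make $R/\sqrt K$ as large as we need. By \eqref{H2}, we have $|Y|\le R^{-3}$ on $\mathcal B$. By \eqref{H1}, we have $[A]\le\sqrt K\,|A|$ on $\A$.

For small $\rho_0\in(0,1)$, the map $(t,Y)\mapsto te^{iY}$ is a diffeomorphism from $G\times\{Y\in\nn:|Y|<\rho_0\}$ onto a neighborhood $\mathcal U$ of $G$. It pulls the Haar measure back to $j_0(1+O(|Y|))\,dt\,dY$, with $j_0>0$. There are finitely many algebras $\A$ up to unitary conjugation, so we may assume $\rho_0\gtrsim1$ and $j_0\gtrsim1$.

Choose a square root $\tau=\tau(t)\in G$ depending measurably on $t$. For fixed $t$, the substitution $Y\mapsto\tau^*Y\tau$ preserves $\nn$, its Lebesgue measure and $|Y|$. We may therefore parametrize $\mathcal U$ by $\tau e^{iY}\tau$ instead, with a density of the same form. Let
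\[
\Omega=\{\tau e^{iY}\tau:\ t\in G,\ Y\in\mathcal B\}\subset\mathcal U.
\]
Lemma \ref{lem:factor} applies on $\Omega$, with $\eta\le1/R$. A linear change of variables shows that $\int_{\mathcal B}e^{-\EE/2}=\gamma(1+O(1/R))$. Hence
\begin{equation}\label{eq:bulk}
\int_\Omega f=j_0\,\gamma\left(\int_Gf+O(1/R)\right).
\end{equation}

We claim that $\Omega$ contains every $U$ with $[U]\le cR$, if $c$ is small. Write $U=A+Y_1+iY_2$, with $A\in\A$ and $Y_1,Y_2\in\nn$. Then $|A|\lesssim1$, so $[Y_l]\le[U]+[A]\lesssim R$, and $|Y_l|\lesssim R^{-3}$. The unitary polar factor of $A$ is thus an element of $G$ within $O(R^{-3})$ of $U$. So $U\in\mathcal U$, say $U=\tau e^{iY}\tau$. By Lemma \ref{lem:calculus},
\[
[Y]\lesssim[\tau^*U\tau^*]\lesssim cR+\sqrt K.
\]
This gives $[Y]\le R$ if $c$ is small and $C_0$ is large, and proves the claim.

We may assume $cR\ge\sqrt K$. Let $\rho\ge cR$, and let $H=A+Y$ be Hermitian, with $A\in\A$ and $Y\in\nn$. If $|H|\le1$ and $[H]\lesssim\rho$, then $|A|\lesssim1$ and $[Y]\lesssim\rho$. These matrices $H$ fill a set of measure $O(\rho^{d^2}\gamma)$. By Lemma \ref{lem:volume} and Lemma \ref{lem:calculus} (iv),
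\[
\int_{U(d)\setminus\Omega}|f|\lesssim\gamma\sum_{l\ge0}(cR+l+1)^{d^2}e^{-(cR+l)^2/2}\lesssim\gamma/R .
\]
Together with \eqref{eq:bulk}, this proves the proposition with $\kappa=j_0\gamma$.
\end{proof}

\subsection{Main result}

By a \emph{resolution} of length $s$ we mean a family $P_1,\dots,P_s$ of nonzero, mutually orthogonal projections with sum $1$. It spans a commutative algebra $\A$, for which $G$ is a torus. We first find a resolution to which Proposition \ref{prop:loc} applies. The coordinate projections will not do in general, as they may violate \eqref{H1}.

\begin{lem}\label{lem:resolution}
There is $C_1=C_1(d)\ge1$ with the following property. Let $K_1=1$, and let $K_{s+1}\ge C_1K_s$ for $1\le s\le d$. Suppose that
\begin{equation}\label{eq:gap}
\EE(H)\ge C_1K_{d+1}\sum_{a<b}|H_{ab}|^2\qquad\text{for all Hermitian }H.
\end{equation}
Then, for some $s\le d$, there is a resolution with $\sum_{i=1}^s\EE(P_i)\le K_s$ whose span satisfies \eqref{H1} with $K\lesssim K_s$ and \eqref{H2} with $\Lambda\gtrsim K_{s+1}$.
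\end{lem}

\begin{proof}
Let $s$ be the largest integer for which some resolution of length $s$ has total energy $\sum\EE(P_i)\le K_s$. It exists because $\EE(1)=0$. By compactness, we may choose a resolution of length $s$ with minimal total energy.

\emph{Proof of \eqref{H1}.} If a Hermitian matrix $Z$ commutes with a projection $P$, then
\begin{equation}\label{eq:commute}
|\EE(P,Z)|\le2\,|Z|\,\EE(P).
\end{equation}
Indeed, $Z'=(1-P)Z$ satisfies $\pm Z'\le|Z|(1-P)$, whence
\[
|\EE(P,Z')|=|\tr\Psi(P)\Psi(Z')|\le|Z|\tr\Psi(P)\Psi(1-P)=|Z|\,\EE(P).
\]
The same bound holds for $\EE(P,PZ)=-\EE(1-P,PZ)$, and \eqref{eq:commute} follows.

Any Hermitian $Z$ is the sum of the matrices $P_iZP_i$ and the matrices $Z^{ij}=P_iZP_j+P_jZP_i$, for $i<j$. The former commute with every $P_l$. The matrix $Z^{ij}$ commutes with $P_i+P_j$, and with $P_l$ for $l\ne i,j$. By \eqref{eq:commute}, all the corresponding pairings are $O(K_s|Z|)$.

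It remains to consider $\EE(P_i-P_j,Z^{ij})$. Conjugate the resolution by the unitary one parameter group generated by $P_jZP_i-P_iZP_j$. The derivatives of $P_i$ and $P_j$ are $Z^{ij}$ and $-Z^{ij}$, and the other projections are fixed. Minimality gives $\EE(P_i-P_j,Z^{ij})=0$, and \eqref{H1} follows.

\emph{Proof of \eqref{H2}.} Let $Y\in\nn$ with $|Y|=1$. We may assume $\EE(Y)\le K_{s+1}$. By \eqref{eq:gap}, the matrices $Y,P_1,\dots,P_s$ are within $O(C_1^{-1/2})$ of their diagonal parts, so they commute up to $O(C_1^{-1/2})$. For large $C_1$ this gives $|Y-\sum_iP_iYP_i|\le\frac12$.

Up to replacing $Y$ by $-Y$, some $Y'=P_iYP_i$ thus has an eigenvalue at least $\frac12$. Choose an open interval of length $1/(2d)$ in $[0,\frac12]$ which contains no eigenvalue of $Y'$. Let $P'$ be the spectral projection of $Y'$ for the eigenvalues to the right of this interval. Then $0\ne P'\le P_i$, and $P'\ne P_i$ because $\tr Y'=0$. By Lemma \ref{lem:calculus},
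\[
[P']\le2d\,[Y']\lesssim[Y]+\sqrt{K_s}.
\]
Replacing $P_i$ by $P'$ and $P_i-P'$ gives a resolution of length $s+1$ and total energy $O(\EE(Y)+K_s)$. By the choice of $s$, this total energy exceeds $K_{s+1}$. If $C_1$ is large, we conclude that $\EE(Y)\gtrsim K_{s+1}$.
\end{proof}

Next, we bound the integral over the torus from below. A real polynomial $p(x_1,\dots,x_s)$ is \emph{stable} if it does not vanish when all the $x_i$ have positive imaginary part. We use the following result \cite[Corollary 2.2]{GKL24}. \emph{Let $p$ be stable with non negative coefficients and $p(\mathbf1)=1$, where $\mathbf 1=(1,\dots,1)$. Let $\alpha\in\Z_{\ge0}^s$, and assume $\sigma:=\sum_i|\partial_ip(\mathbf1)-\alpha_i|<1$. Then the coefficient of $x^\alpha$ in $p$ is at least}
\begin{equation}\label{eq:GKL}
(1-\sigma)^s\prod_{i=1}^s\frac{\alpha_i^{\alpha_i}e^{-\alpha_i}}{\alpha_i!}.
\end{equation}
This bound deteriorates as $\alpha$ grows. A truncation will give us one which is independent of $m$.

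\begin{lem}\label{lem:torus}
Let $G$ be the torus of a resolution with $\EE(P_i)\le K$ for all $i$, where $K\ge1$. Then $\int_Gf$ is real and $\int_Gf\gtrsim K^{-d}$.
\end{lem}

\begin{proof}
Consider $q(x)=\det\bigl(\sum_ix_i\Psi(P_i)\bigr)$. The matrices $\Psi(P_i)$ are positive semidefinite with sum $1$. Hence $q$ is stable, $q(\mathbf1)=1$, and the coefficients of $q$ are non negative by the Cauchy--Binet formula. With $n_i=\tr\Psi(P_i)=m\tr P_i\in\Z$, we may therefore write
\[
q(x)=\mathbb E\prod_ix_i^{n_i+\xi_i}
\]
for a finitely supported random vector $\xi\in\Z^s$ with $\sum\xi_i=0$. Then $\int_Gf=\mathbb P(\xi=0)$.

Setting $x_j=1$ for $j\ne i$ shows that $n_i+\xi_i$ is distributed as a sum of independent Bernoulli variables, whose parameters are the eigenvalues of $\Psi(P_i)$. Thus
\[
\mathbb E\,\xi_i=0,\qquad\mathbb E\,\xi_i^2=\EE(P_i)\le K,\qquad\mathbb E\,\xi_i^4\le3K^2+K .
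\]
For an integer $L\ge1$, set
\[
q_L(x)=\mathbb E\Bigl(w(\xi)\prod_ix_i^{L+\xi_i}\Bigr),\qquad w(\xi)=\prod_i\frac{L!\,L^{\xi_i}}{(L+\xi_i)!},
\]
with $w(\xi)=0$ if some $\xi_i<-L$. Since $\sum\xi_i=0$, we have
\[
q_L=\lim_{M\to\infty}\ \prod_i\Bigl(\frac{L!}{(M+n_i)!}\,\partial_i^{\,M+n_i-L}\Bigr)\bigl((x_1\cdots x_s)^Mq\bigr).
\]
By the Gauss--Lucas and Hurwitz theorems, $q_L$ is stable or zero.

The $i$-th factor of $w$ lies in $[0,1]$ and is at least $1-\xi_i^2/L$. So $0\le1-w\le\sum_i\xi_i^2/L$, and
\[
q_L(\mathbf1)\ge1-\frac{dK}{L},\qquad|\partial_iq_L(\mathbf1)-Lq_L(\mathbf1)|=\bigl|\mathbb E\bigl((w-1)\xi_i\bigr)\bigr|\lesssim\frac{K^{3/2}}{L}.
\]
Take $L=\lceil CK^2\rceil$ with $C$ large. Then $q_L(\mathbf1)\ge\frac12$, and \eqref{eq:GKL} applies to $q_L/q_L(\mathbf1)$ with $\alpha=(L,\dots,L)$ and $\sigma\le\frac12$. The coefficient of $x^\alpha$ in $q_L$ is $\mathbb P(\xi=0)$. By Stirling's formula, it is $\gtrsim L^{-s/2}\gtrsim K^{-d}$.
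\end{proof}

\begin{thm}\label{thm:main}
There is $N(d)$ such that the following holds whenever $\mu$ has $d$ nonzero parts and $\mu_j-\mu_{j+1}\ge N(d)$ for $1\le j<d$. We have $J_\mu(\Phi)>0$ for every strictly positive map $\Phi\colon M_d\to M_{|\mu|}$, and $J_\mu(\Phi)\ge0$ for every positive one. Consequently, $s_\mu(E,h)$ is weakly (semi)positive for every Griffiths (semi)positive bundle of rank at least $d$.
\end{thm}

\begin{proof}
Let $C_2\ge C_1$ be a large constant, and define
\[
K_1=1,\qquad K_{s+1}=C_2K_s^{8d},\qquad N(d)=C_1K_{d+1}.
\]
Let $\Phi$ be strictly positive. By Lemma \ref{lem:scaling}, we may assume that it is normalized. By \eqref{eq:energy}, the balanced map \eqref{eq:Psi} satisfies \eqref{eq:gap}.

Lemma \ref{lem:resolution} provides a torus $G$ with $K\lesssim K_s$ and $\Lambda\gtrsim C_2K_s^{8d}$, the implicit constants being independent of $C_2$. For large $C_2$, Proposition \ref{prop:loc}, Formula \eqref{eq:Jf} and Lemma \ref{lem:torus} give
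\[
\kappa^{-1}J_\mu(\Phi)\ge c\,K_s^{-d}-C\,C_2^{-1/8}K_s^{-d}>0 .
\]
If $\Phi$ is only positive, apply this to $Z\mapsto\Phi(Z)+\epsilon(\tr Z)1$ and let $\epsilon\to0$. The statement on Schur forms follows from Lemma \ref{lem:apolar} and Formula \eqref{eq:flag}.
\end{proof}

Weak semipositivity is not preserved by wedge products in general. It is nevertheless preserved for the forms above, if the gaps are large enough.

\begin{cor}
Let $(E_1,h_1),\dots,(E_l,h_l)$ be Griffiths semipositive bundles over $X$. Let $\mu^1,\dots,\mu^l$ be partitions with $d$ nonzero parts in total, and suppose that in each of them consecutive nonzero parts differ by at least $N(d)$. Then $\bigwedge_as_{\mu^a}(E_a,h_a)$ is weakly semipositive.
\end{cor}

\begin{proof}
Arguing as in Lemma \ref{lem:apolar} and using \eqref{eq:flag}, we must show that $\prod_a\Delta_{\mu^a}(\partial_{Z_a})\,p\ge0$, where $p=\det\sum_a\Phi_a(Z_a)$ and the maps $\Phi_a$ are positive. Apply \eqref{eq:fischer} in each variable $Z_a$. It shows that the sign is unchanged if we multiply $p$ by $\prod_a(\det Z_a)^{n_a}$ and add $n_a\ge 0$ to each nonzero part of $\mu^a$.

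Choose the $n_a$ so that the juxtaposition of the new partitions is a partition $\mu$ with gaps at least $N(d)$. View the $Z_a$ as the diagonal blocks of $Z\in M_d$. The new polynomial is $\det\Phi(Z)$ for a positive map $\Phi$. Since it involves only the diagonal blocks, $\Delta_\mu(\partial)$ acts on it as the product of the operators attached to the new partitions. Theorem \ref{thm:main} now applies.
\end{proof}

\begin{rem}
For $d\ge2$, the polynomial $s_\mu$ does not belong to the cone $\mathcal F(r)$ of \cite{DF22}. To see this, take the sum of a flat bundle and a line bundle with curvature $\omega>0$. On this bundle $s_\mu$ vanishes, whereas every nonzero element of degree $k$ of $\mathcal F(r)$ gives a positive multiple of $\omega^k$.
\end{rem}

\section{Application to pinched and twisted bundles}

The positivity of all Schur forms is known under several stronger curvature conditions: Bott--Chern nonnegativity \cite{Li21}, Nakano or dual Nakano positivity \cite{Fin22}, and strongly decomposable positivity \cite{Wan24}. We now show that, in high degree, a mild quantitative form of Griffiths positivity is enough.

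Let $0<\delta\le1$. We say that the curvature is \emph{$\delta$-pinched} at $x$ if there is a positive definite $(1,1)$-form $\omega$ on $T_{X,x}$ such that
\[
\delta\,|v|_h^2\,\omega\le\langle\theta v,v\rangle_h\le|v|_h^2\,\omega\qquad\text{for all }v\in E_x .
\]
Griffiths positivity at $x$ means exactly that this holds for some $\delta>0$.

\begin{thm}\label{thm:pinched}
For every $d$ there is $N'(d)$ with the following property. Let $\mu$ be any partition of $k$ with $d$ nonzero parts, and let $(E,h)$ have rank at least $d$. If the curvature is $\delta$-pinched at $x$ and $\delta^2k\ge N'(d)$, then $s_\mu(E,h)$ is weakly positive at $x$.
\end{thm}

\begin{proof}
We must show that $J_\mu(\Phi)>0$ for the maps $\Phi$ given by \eqref{eq:Phi}. Normalize $\Phi$ by Lemma \ref{lem:scaling}, and let $\Psi$ be as in \eqref{eq:Psi}. The pinching condition becomes
\[
\delta\,\alpha(Z)\,B\le\Phi(Z)\le\alpha(Z)\,B\qquad\text{for }Z\ge0,
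\]
where $B>0$ and $\alpha$ is a positive linear functional with $\alpha(1)=1$. Taking $Z=1$ gives $1\le B\le\delta^{-1}$. Hence $\Phi(Z)\ge\delta^2|\Phi(Z)|\cdot1$ for all $Z\ge0$.

Put $\lambda=\delta^2k$. For a projection $P$, Formula \eqref{eq:energy} gives $\EE(P)\ge\tr\Phi(P)(1-\Phi(P))$. If $\tr DP\le k/2$, it follows that
\begin{equation}\label{eq:small}
|\Phi(P)|\le2\EE(P)/\lambda,\qquad\text{and}\qquad\tr DP\le2\EE(P)\ \text{ if }\ \EE(P)\le\lambda/4 .
\end{equation}

We shall choose numbers $1=K_1<\dots<K_{d+1}$, each large in terms of $d$ and the preceding one, and set $N'(d)=4dK_{d+1}$. Then $\mu_1\ge k/d>K_{d+1}$. So one of the $d$ intervals $(K_s,K_{s+1}]$ contains no part of $\mu$. Fix such an $s$.

Let $\nu$ be the possibly empty partition formed by the parts $\mu_a\le K_s$, and let $\ell<d$ be their number. Let $\Pi$ be the projection onto the last $\ell$ coordinates, so that $\tr D\Pi=|\nu|\le dK_s\le k/2$. We apply Proposition \ref{prop:loc} to
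\[
\A=\C(1-\Pi)\oplus\Pi M_d\Pi .
\]

\emph{Condition \eqref{H1}.} Since $\EE(1,\cdot)=0$, it suffices to consider $A=\Pi A\Pi$. If $A$ is Hermitian, then $\pm\Phi(A)\le|A|\,\Phi(\Pi)$. So, for any such $A$,
\begin{equation}\label{eq:tail}
\|\Phi(A)\|_1\le2dK_s|A|,\qquad|\Phi(A)|\le2|A|\,|\Phi(\Pi)| .
\end{equation}
Moreover, $\tr\Phi(A\circ Z)=\tr D(A\circ Z)$ and the last sum in \eqref{eq:energy} involve only parts of $\nu$. Thus \eqref{H1} holds with $K\lesssim K_s$. In particular $\EE(\Pi)\lesssim K_s$, and \eqref{eq:small} gives $|\Phi(\Pi)|\lesssim K_s/K_{s+1}$.

\emph{Condition \eqref{H2}.} We claim that every projection $P$ satisfies
\begin{equation}\label{eq:distP}
\dist(P,\A)\lesssim[P]/\sqrt{K_{s+1}}.
\end{equation}
We may assume that $\EE(P)\le K_{s+1}\le\lambda/4$. Replacing $P$ by $1-P$, we may also assume $\tr DP\le k/2$. By \eqref{eq:small},
\[
K_{s+1}\,|(1-\Pi)P|^2\le K_{s+1}\tr(1-\Pi)P\le\tr DP\le2\EE(P).
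\]
As $|P-\Pi P\Pi|\le2|(1-\Pi)P|$, the claim follows.

Let $Y$ be Hermitian, with distinct eigenvalues $y_0<y_1<\cdots$. Then $Y=y_0+\sum_{i\ge1}(y_i-y_{i-1})P_i$, where $P_i$ is the spectral projection for $[y_i,\infty)$. Each term of the sum is a $1$-Lipschitz function of $Y$. By Lemma \ref{lem:calculus} (ii), the estimate \eqref{eq:distP} therefore holds for $Y$ too. If $Y\in\nn$, then $|Y|\lesssim\dist(Y,\A)$. Hence \eqref{H2} holds with $\Lambda\gtrsim K_{s+1}$.

\emph{The integral over $G$.} The function $f$ is invariant under scalars. Viewing $U(\ell)$ inside $\Pi M_d\Pi$, we get from \eqref{eq:Jf}
\[
\int_Gf=\int_{U(\ell)}\det\bigl(1+\Phi(W-\Pi)\bigr)\,\overline{\Delta_\nu(W)}\,dW .
\]
By \eqref{eq:tail}, the matrix $\Phi(W-\Pi)$ has trace norm $O(K_s)$ and operator norm $O(K_s/K_{s+1})$. Its trace is $\tr D_\nu W-|\nu|$, where $D_\nu=\operatorname{diag}(\nu)$, and this has non positive real part. If $K_{s+1}\ge CK_s^2$, then \eqref{eq:det2} gives
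\[
\int_Gf=\beta_\nu+O(K_s^2/K_{s+1}),\qquad\beta_\nu:=e^{-|\nu|}\int_{U(\ell)}e^{\tr D_\nu W}\,\overline{\Delta_\nu(W)}\,dW,
\]
with $\beta_\emptyset=1$. Only the term of degree $|\nu|$ of the exponential contributes, so \eqref{eq:fischer} yields
\[
\beta_\nu=e^{-|\nu|}\gamma_\nu^{-1}\Delta_\nu(D_\nu)>0 .
\]

There are finitely many partitions with fewer than $d$ parts, all at most $K_s$. Let $\beta>0$ be the minimum of $\beta_\nu$ over them; it depends only on $d$ and $K_s$. If $K_{s+1}$ is large enough in terms of $d$ and $K_s$, then Proposition \ref{prop:loc} applies and gives
\[
\kappa^{-1}J_\mu(\Phi)\ge\beta-CK_s^2/K_{s+1}-CK_{s+1}^{-1/8}>0.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:twist}
Let $C(r)=2\max_{d\le r}\sqrt{N'(d)}$. If $(E,h)$ is Griffiths (semi)positive of rank $r$ and $\varepsilon\ge C(r)/\sqrt k$, then all the Schur forms of degree $k$ of $E\otimes(\det E)^\varepsilon$ are weakly (semi)positive.
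\end{cor}

\begin{proof}
The statement is pointwise, so by continuity it suffices to treat the positive case. Write $c_1=c_1(E,h)$. For a unit vector $v$,
\[
\varepsilon\,c_1\le\langle\theta v,v\rangle_h+\varepsilon\,c_1\le(1+\varepsilon)\,c_1 .
\]
The twisted curvature is thus $\delta$-pinched with $\delta=\varepsilon/(1+\varepsilon)$. If $\varepsilon\le1$, then $\delta\ge\varepsilon/2$ and Theorem \ref{thm:pinched} applies. If $\varepsilon\ge1$, the twisted curvature is Nakano positive, because $E\otimes\det E$ is so \cite{DS80}. The Schur forms of a Nakano positive bundle are weakly positive by \cite[Theorem 1.1]{Fin22}.
\end{proof}

\subsection{Examples}

We finish by showing that the hypothesis on the gaps cannot be dropped, and that the order $1/\sqrt k$ cannot be improved. The input is Du's theorem \cite[Theorem 1.1]{Du26}: there is a Griffiths positive bundle of rank $9$ on a $9$-dimensional manifold whose form $c_9$ is negative at some point. By Lemma \ref{lem:apolar}, its curvature there gives a positive map $\Phi_0\colon M_9\to M_9$ with $J_{(1^9)}(\Phi_0)<0$.

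Any tensor with the Hermitian symmetry of a curvature tensor is the curvature at a point of a local metric, so we work with tensors. A semipositive example can always be made positive by a small perturbation. We use the branching rule
\begin{equation}\label{eq:branch}
s_\mu(x_0,x)=\sum_{\mu_1\ge\nu_1\ge\mu_2\ge\nu_2\ge\cdots}x_0^{|\mu|-|\nu|}\,s_\nu(x).
\end{equation}

\begin{ex}[Exceptions on the walls]\label{ex:walls}
\emph{If $9\le d\le r$ and the nine smallest nonzero parts of $\mu$ are equal, then Griffiths' conjecture fails for $s_\mu$ in rank $r$.}

First take $\mu=(a^9)$ and $r=9$, so that $s_\mu=\Delta_\mu$. The positive map $\Phi(Z)=\Phi_0(Z)\oplus Z^{\oplus(a-1)}$ satisfies $J_\mu(\Phi)=J_{(1^9)}(\Phi_0)<0$.

Next, suppose that $F$ is Griffiths semipositive on $\C^{|\nu|}$ with $s_\nu(F)<0$, and let $M\ge\nu_1$. Let $L$ be a line bundle on $\C^M$ with curvature $\omega>0$. On $\C^M\times\C^{|\nu|}$, Formula \eqref{eq:branch} gives
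\[
s_{(M,\nu)}(L\oplus F)=\omega^M\wedge s_\nu(F)<0 .
\]
Iterating, and then adding flat summands, proves the claim. In particular, for $r\ge10$ and large $k$, the number of Schur polynomials of degree $k$ for which the conjecture fails lies between positive constant multiples of $k^{r-9}$ and $k^{r-2}$.
\end{ex}

\begin{ex}[Optimality of the twist]\label{ex:sharp}
Let $r\ge10$; here the constants depend on $r$. Let $F$ be the sum of Du's tensor on $\C^9$ and a flat bundle of rank $r-10$, so that $c_9(F)<0$. With $L$ as above, take
\[
E=L\oplus F\ \text{ on }\ \C^M\times\C^9,\qquad\mu=(M,1^9),\qquad k=M+9 .
\]
The form $s_\mu$ of $E\otimes(\det E)^\varepsilon$ equals $\omega^M\wedge\varphi_9(F)$, where $\varphi_9$ is the homogeneous part of degree $9$ of the symmetric polynomial
\[
\varphi(x)=s_\mu(1+u,\,x_1+u,\dots,x_{r-1}+u),\qquad u=\varepsilon\Bigl(1+\sum_ax_a\Bigr).
\]
Put $\rho=M^{-1/2}$ and $\varepsilon=\eta\rho$, with $0\le\eta\le1$. Let $x=\rho y$, with $y$ in the unit polydisc of $\C^{r-1}$. Then $u=O(\eta\rho)$ and $1+u=(1+\varepsilon)(1+O(\eta/M))$.

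The partitions occurring in \eqref{eq:branch} are $\nu=(a,1^8)$ and $\nu=(a,1^9)$, with $1\le a\le M$. The only one of size $9$ is $(1^9)$, and there are at most two of each larger size. Since $|s_\nu(z)|\le(\sum|z_a|)^{|\nu|}$, we obtain for large $M$
\begin{align*}
\varphi(\rho y)&=(1+u)^M\bigl(s_{(1^9)}(\rho y_1+u,\dots,\rho y_{r-1}+u)+O(\rho^{10})\bigr)\\
&=(1+\varepsilon)^M\rho^9\bigl(s_{(1^9)}(y)+O(\eta+\rho)\bigr).
\end{align*}
By Cauchy's estimates, the coefficients of $(1+\varepsilon)^{-M}\varphi_9-s_{(1^9)}$ are $O(\eta+\rho)$. Hence $\varphi_9(F)<0$ when $\eta$ and $\rho$ are small.

So there is $c(r)>0$ such that, for all large $k$ and all $0\le\varepsilon\le c(r)/\sqrt k$, the form $s_{(k-9,1^9)}$ of $E\otimes(\det E)^\varepsilon$ is negative. This completes the proof of the Main Application. For $\varepsilon>0$ the twisted curvature is $\varepsilon/(1+\varepsilon)$-pinched, so the exponent of $\delta$ in Theorem \ref{thm:pinched} is optimal as well.
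\end{ex}

\end{document}
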